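\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\Ql}{\overline{\Q}_\ell}

\begin{document}

\title[An Ax-Katz theorem]{An Ax-Katz theorem on smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
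Let $X$ be the zero set of sections of very ample line bundles on a smooth
projective variety $Y$ over $\F_q$. Fakhruddin and Rajan asked whether the
Ax-Katz theorem, which concerns $Y=\P^N$, has an analogue in this setting. We
show that it does. However singular $X$ may be, the number of points of
$Y\setminus X$ is divisible by $q^\kappa$, where $\kappa$ is the Hodge type of
one smooth complete intersection of the same type with nonzero vanishing
cohomology. When the data lift to characteristic $0$, we also give an exponent
in closed form. It yields a sharp bound for the Hodge level of $X$ which does
not involve the number of equations.\\
\ \\
{\bf Un th\'eor\`eme d'Ax-Katz sur les vari\'et\'es projectives lisses.}\\ \ \\
{\bf R\'esum\'e}: Nous \'etendons le th\'eor\`eme d'Ax-Katz aux lieux des
z\'eros de sections de fibr\'es en droites tr\`es amples sur une vari\'et\'e
projective lisse, ce qui r\'epond \`a une question de Fakhruddin et Rajan. Nous
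en d\'eduisons une borne optimale pour le niveau de Hodge, ind\'ependante du
nombre d'\'equations.
\end{abstract}
\maketitle

{\bf Version fran\c{c}aise abr\'eg\'ee}. Soient $Y$ une vari\'et\'e projective
lisse sur $\F_q$ et $X\subset Y$ le lieu des z\'eros de sections quelconques de
fibr\'es tr\`es amples $L_1,\ldots,L_r$. Supposons qu'une intersection
compl\`ete lisse de m\^eme type ait une cohomologie \'evanescente non nulle et
soit de type de Hodge $\kappa$ relativement \`a $Y$. Alors $q^\kappa$ divise
les valeurs propres de Frobenius sur $H^*_c(Y\setminus X)$. La preuve repose
sur la transformation de Radon. Lorsque les donn\'ees se rel\`event en
caract\'eristique nulle, un th\'eor\`eme d'annulation fournit un exposant
explicite, en termes du faisceau canonique et de l'anneau de coordonn\'ees de
$Y$.

\section{Introduction}

Let $Y$ be a smooth, projective, geometrically connected variety of dimension
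$N\ge 1$ over the field $k=\F_q$ of characteristic $p$. Let $L_1,\ldots,L_r$,
$r\ge 1$, be very ample line bundles on $Y$, let $f_i\in H^0(Y,L_i)$, and put
\begin{gather}\label{1.1}
X=\{f_1=\ldots=f_r=0\},\qquad U=Y\setminus X.
\end{gather}
Nothing is assumed on the dimension or on the singularities of $X$. Cohomology
over $k$ means $\Ql$-cohomology of the base change to $\bar k$, with
$\ell\ne p$. We call a cohomology group {\it $\kappa$-divisible} if each
eigenvalue of the geometric Frobenius on it is $q^\kappa$ times an algebraic
integer. By the trace formula, if all $H^i_c(U)$ are $\kappa$-divisible, then
\begin{gather}\label{1.2}
|X(\F_{q^m})|\equiv |Y(\F_{q^m})| \ \ {\rm mod}\ q^{m\kappa}
\quad\text{for all } m\ge 1.
\end{gather}

For $Y=\P^N$ and $L_i=\sO(d_i)$, $d_1\ge\ldots\ge d_r\ge 1$, the theorem of Ax
and Katz (\cite{Ka}) is the congruence \eqref{1.2} with
\begin{gather}\label{1.3}
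\kappa=\max\Big\{0,\Big\lceil\frac{N+1-d_1-\ldots-d_r}{d_1}\Big\rceil\Big\}.
\end{gather}
Esnault and Katz (\cite{EK}) proved that the groups $H^i_c(U)$ are indeed
$\kappa$-divisible. Over $\C$, the same number bounds their Hodge type from
below (\cite{DeSGA}, \cite{DD}, \cite{E}, \cite{ENS}). For equations on affine
space there is also a version in terms of Newton polyhedra (\cite{AS}).

For a general $Y$ and a singular $X$, the known congruences are modulo $q$.
Fakhruddin and Rajan (\cite{FR}, Corollary 1.5) generalized the
Chevalley-Warning theorem: if
$(\omega_Y\otimes L_1\otimes\ldots\otimes L_r)^{-1}$ is ample, then
$|X(k)|\equiv 1$ mod $q$. Directly after this corollary, they ask whether an
analogue of the Ax-Katz theorem holds in the situation \eqref{1.1}. Berthelot,
Esnault and R\"ulling (\cite{BER}) obtained the congruence modulo $q$ for
special fibres of regular models from a Hodge theoretic hypothesis. Higher
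congruences fail for regular models in general (\cite{E2}).

In this note we answer the question of \cite{FR}. For a smooth closed
subvariety $Z$ of a smooth projective variety $Y$ over any field, let
$HT(Y,Z)$ be the supremum of the integers $\kappa$ such that
\begin{gather}\label{1.4}
H^j(Y,\Omega^s_Y)\xrightarrow{\ \sim\ } H^j(Z,\Omega^s_Z)
\quad\text{for all } j \text{ and all } s<\kappa.
\end{gather}
Over $\C$ this is the Hodge type $HT(H^*_c(Y\setminus Z))$, where
$HT(H)\ge\kappa$ means $F^\kappa H=H$. By a {\it lifting} we mean a smooth
projective scheme over the ring of integers $\fo$ of a $p$-adic field $K$ with
residue field $k$, together with relatively very ample line bundles and
sections of them, which reduce to $(Y,L_i,f_i)$. We then fix an embedding
$K\subset\C$, write $Y_\C$ for the complex fibre, and keep the notation $L_i$.
A smooth complete intersection of type $(L_1,\ldots,L_r)$ is a smooth zero
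scheme of codimension $r$ of sections of the $L_i$.

\begin{thm}\label{thmA}
Let $X_0$ be a smooth complete intersection of type $(L_1,\ldots,L_r)$ in
$Y_0$, where either $Y_0=Y_{\bar k}$, or $Y_0=Y_\C$ for some lifting. Assume
that the Betti numbers satisfy $b_{N-r}(X_0)>b_{N-r}(Y_0)$, and put
$$\kappa=HT(Y_0,X_0).$$
Then $H^i_c(U)$ is $\kappa$-divisible for all $i$. In particular \eqref{1.2}
holds.
\end{thm}

To obtain a formula like \eqref{1.3}, one has to take the equations of $Y$
itself into account. Choose an embedding $Y_\C\subset\P^M$, with homogeneous
coordinate ring $R$, and an integer $\delta\ge 2$ such that
\begin{gather}\label{1.5}
{\rm Tor}^R_{i+1}(\C,\C)\ \text{ lies in degrees }\le 1+i(\delta-1)
\quad\text{for all } i\ge 0.
\end{gather}
Thus $\delta-1$ bounds the rate of $R$ in the sense of Backelin. Condition
\eqref{1.5} holds if the ideal of $Y_\C$ has a Gr\"obner basis in degrees
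$\le\delta$ (\cite{ERT}), so $\delta$ always exists. It holds for complete
intersections of degrees $\le\delta$. It holds with $\delta=2$ exactly when $R$
is a Koszul algebra.

\begin{thm}\label{thmB}
Assume given a lifting, and $\delta$ as in \eqref{1.5}. Put
$E=L_1\oplus\ldots\oplus L_r$, and let $\kappa$ be the least integer $j\ge 0$
such that
\begin{gather}\label{1.6}
H^0\big(Y_\C,\ \omega\otimes\det E\otimes S^j(E\oplus\sO(\delta))\big)\ne 0.
\end{gather}
Then $H^i_c(U)$ is $\kappa$-divisible for all $i$. In particular \eqref{1.2}
holds.
\end{thm}

There is no condition on $p$, and none on the Betti numbers. Suppose that
$L_i=\sO(d_i)$, $d_1\ge\ldots\ge d_r$, and let $\iota$ be the least integer
with $H^0(Y_\C,\omega(\iota))\ne 0$. Then the exponent is
\begin{gather}\label{1.7}
\kappa=\max\Big\{0,\Big\lceil
\frac{\iota-d_1-\ldots-d_r}{\max\{d_1,\delta\}}\Big\rceil\Big\}.
\end{gather}
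So as soon as $d_1\ge\delta$, the formula of Ax and Katz holds on $Y$ with
$\iota$ in place of $N+1$. Proposition \ref{sharp} shows that it is then
optimal, over every finite field, for Frobenius split and projectively normal
Fano varieties with $\omega_Y=\sO(-\iota)$. By Remark \ref{ex}, one can omit
neither $\delta$ from \eqref{1.7} nor the condition on $b_{N-r}$ from Theorem
\ref{thmA}. Theorem \ref{thmA} does not require $Y$ to lift. We do not know
whether a formula like \eqref{1.7} holds without a lifting.

The bounds for singular varieties in \cite{EK} and \cite{WZ} involve the number
of equations. At the end of the note (Theorem \ref{level}) we derive from
\eqref{1.7} a bound for the level $\max|a-b|$ of the Hodge numbers $h^{a,b}$,
and for its analogue over $k$, which does not.

For smooth $X$, the divisibility is an instance of the inequality between
Newton and Hodge polygons (\cite{Ma}). We pass to arbitrary $X$ by means of
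Brylinski's Radon transform (\cite{Br}); see \cite{Be} for its application to
the family of all hyperplane sections. For Theorem \ref{thmB} we bound the
Hodge type by the criterion of \cite{E}, Proposition 1.2. As in \cite{EW},
Proposition 2.1, it is checked term by term, by resolving sheaves of forms by
line bundles.

\section{The proof of Theorem \ref{thmA}}

A constructible $\Ql$-complex on a variety over $k$ is called $\nu$-divisible
at a closed point $x$ if the cohomology of its stalk is $\nu$-divisible
relative to the residue field $k(x)$. It is called $\nu$-divisible if this
holds at all closed points. The notion is insensitive to finite extensions of
$k$, and we make such extensions freely. If two terms of a distinguished
triangle are $\nu$-divisible, so is the third. Deligne's integrality theorem
(\cite{DeInt}, 5.2.2), applied to $\sF(\nu)$, says that
\begin{gather}\label{2.1}
\sF\ \text{ $\nu$-divisible on } T\ \Longrightarrow\
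H^*_c(T,\sF)\ \text{ $\nu$-divisible}.
\end{gather}
We begin with the smooth case.

\begin{lem}\label{smooth}
Let $Z\subset Y$ be a smooth complete intersection of very ample divisors,
possibly empty. Assume either that $HT(Y,Z)\ge\nu$, or that $(Y,Z)$ is the
reduction of a pair of smooth projective $\fo$-schemes with
$HT(Y_\C,Z_\C)\ge\nu$. Then $H^*_c(Y\setminus Z)$ is $\nu$-divisible.
\end{lem}

\begin{proof}
We first show that the kernel and the cokernel of
\begin{gather}\label{2.2}
H^i_{\rm cris}(Y)_\Q\to H^i_{\rm cris}(Z)_\Q
\end{gather}
have slopes $\ge\nu$. In the first case, let $C$ be the cone of
$R\Gamma_{\rm cris}(Y)\to R\Gamma_{\rm cris}(Z)$. The de Rham-Witt complex
carries the Nygaard filtration $\mathcal N^\bullet$. Frobenius is divisible by
$p^s$ on $\mathcal N^s$, and
$\mathcal N^s/\mathcal N^{s+1}\simeq\tau_{\le s}\Omega^\bullet$ (\cite{BMS},
8.1). By \eqref{1.4} and the Cartier isomorphism, $\mathcal N^\nu C\to C$ is a
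quasi-isomorphism. Hence Frobenius is divisible by $p^\nu$ on $H^*(C)$. In the
second case, \eqref{2.2} is a morphism of weakly admissible filtered
$\varphi$-modules, by the crystalline comparison theorem (\cite{Ts}). Its
kernel and cokernel are weakly admissible, and their Hodge filtrations have no
jump below $\nu$. Weak admissibility, applied to the part of smallest slope,
gives the claim.

By \cite{KM}, the characteristic polynomials of Frobenius on $H^i(Y)$ and on
$H^i(Z)$ lie in $\Z[t]$, and they agree with the crystalline ones. So they have
the same roots of valuation ${\rm ord}_q<\nu$ in $\overline\Q_p$, with the same
multiplicities. The map $H^i(Y)\to H^i(Z)$ is bijective for $i<\dim Z$ and
injective for $i=\dim Z$ by the weak Lefschetz theorem. It is then surjective
for $i>\dim Z$ by the hard Lefschetz theorem on $Z$. Therefore the
characteristic polynomial on its kernel or cokernel is either $1$ or the
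quotient of the two polynomials. It is monic, lies in $\Z[t]$, and all its
roots in $\overline\Q_p$ satisfy ${\rm ord}_q\ge\nu$. Thus these kernels and
cokernels are $\nu$-divisible, and so is $H^*_c(Y\setminus Z)$.
\end{proof}

Let $\sF$ be a perverse sheaf on an affine variety $A$, and let $T\subset A$ be
defined by $s$ equations. Artin's theorem gives $H^i_c(A,\sF)=0$ for $i<0$. As
$A\setminus T$ is a union of $s$ affine open sets, it also gives
$H^i_c(A\setminus T,\sF)=0$ for $i<1-s$. Hence
\begin{gather}\label{2.3}
H^i_c(T,\sF)=0\quad\text{for } i<-s.
\end{gather}
The next lemma could be deduced from the stability of integrality under direct
images (see \cite{Z}). We give a direct argument.

\begin{lem}\label{IC}
Let $\sF$ be a simple perverse sheaf with support $S$ on a variety over $k$. If
$\sF$ is $\nu$-divisible on a dense open subset of $S$, then it is
$\nu$-divisible.
\end{lem}

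\begin{proof}
Call a closed point bad if $\sF$ is not $\nu$-divisible there. Suppose that the
closure $Z$ of the set of bad points is not empty, and put $s=\dim Z<\dim S$.
Since $\sF$ is an intermediate extension, the support of $\sH^i(\sF)$ has
dimension $<s$ for $i\ge -s$. So there is a bad point $x$ at which the stalk of
$\sF$ lies in degrees $<-s$. In a small affine neighbourhood of $x$, choose $T$
defined by $s$ equations with $T\cap Z=\{x\}$. By \eqref{2.3}, the boundary map
$$H^i(x,\sF)\to H^{i+1}_c(T\setminus\{x\},\sF)$$
is injective for $i<-s$. Its target is $\nu$-divisible by \eqref{2.1}. Thus $x$
is not bad, a contradiction.
\end{proof}

Let now $P$ be a smooth, geometrically connected, closed subvariety of
dimension $n\ge 1$ of a projective space over $k$, and let $B$ be the dual
projective space. For a linear subspace $\Lambda\subset B$, let $Z_\Lambda$ be
the intersection of $P$ with all the hyperplanes belonging to $\Lambda$. Fix an
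integer $\mu$, and consider for $0\le e\le\dim B$ the condition
\begin{gather*}
(C_e)\qquad H^*_c(P\setminus Z_\Lambda)\ \text{ is $(\mu-e)$-divisible for
general $\Lambda$ of dimension $e$}.
\end{gather*}
Here ``general'' refers to the closed points of a dense open subset of the
Grassmannian.

\begin{prop}\label{radon}
Assume one of the following.
\begin{itemize}
\item[(i)] $(C_0)$ holds, and the smooth hyperplane sections $D$ of $P$ satisfy
$b_{n-1}(D)>b_{n-1}(P)$.
\item[(ii)] $(C_e)$ holds for all $e$.
\end{itemize}
Then $H^*_c(P\setminus H)$ is $\mu$-divisible for every hyperplane $H$.
\end{prop}

\begin{proof}
Let $\sD\subset P\times B$ be the incidence variety and $\pi:\sD\to B$ the
projection. Let $\sK$ be the direct image with compact supports, on $B$, of the
constant sheaf on $(P\times B)\setminus\sD$. Its stalk at $H$ is
$R\Gamma_c(P\setminus H)$, so we have to show that $\sK$ is $\mu$-divisible. It
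is enough to do this for the constituents of $\sK$, by which we mean the
composition factors of its perverse cohomology sheaves.

On a dense open subset of $B$, a constituent with support $B$ is, up to a
shift, a subquotient of some $\sH^i(\sK)$. By $(C_0)$ and Lemma \ref{IC}, all
such constituents are $\mu$-divisible.

For the others we use the triangle
\begin{gather}\label{2.4}
\sK\to R\Gamma(P)\otimes\overline{\Q}_{\ell,B}\to R\pi_*\Ql\xrightarrow{+1}.
\end{gather}
Up to a shift, $R\pi_*\Ql$ is the Radon transform of the geometrically simple
perverse sheaf $\overline{\Q}_{\ell,P}[n]$. Over $\bar k$, and modulo complexes
with constant cohomology sheaves, the Radon transform is an equivalence of
categories which is exact for the perverse $t$-structures (\cite{Br};
\cite{KW}, Chapter IV). Therefore $\sK_{\bar k}$ has at most one nonconstant
constituent, counted with multiplicity.

Assume (i). The variety $\sD$ is a projective bundle over $P$, hence smooth.
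Consider the local system $R^{n-1}\pi_*\Ql$ on the open set of smooth
hyperplane sections. By the decomposition theorem (\cite{BBD}), it is
geometrically semisimple, and its invariants come from $H^{n-1}(\sD)$. The ring
$H^*(\sD)$ is generated by $H^*(P)$ and the hyperplane class of $B$, so the
invariants come from $H^{n-1}(P)$. By (i), the local system has a nonconstant
simple factor. So the nonconstant constituent of $\sK_{\bar k}$ has support
$B$. Thus all constituents have support $B$, and we are done.

Assume (ii), and that $\sK$ has a constituent $\sF$ whose support $S$ has
codimension $e>0$. Then $\sF$ is geometrically simple, it occurs once, and all
the other constituents are $\mu$-divisible. Let $\Lambda$ be general of
dimension $e$. As $(P\times\Lambda)\setminus\sD$ is an $\A^e$-bundle over
$P\setminus Z_\Lambda$, one has
\begin{gather}\label{2.5}
R\Gamma(\Lambda,\sK)=R\Gamma_c(P\setminus Z_\Lambda)(-e)[-2e].
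\end{gather}
This is $\mu$-divisible by $(C_e)$. By \eqref{2.1}, so is the cohomology on
$\Lambda$ of each constituent other than $\sF$. Hence $R\Gamma(\Lambda,\sF)$ is
$\mu$-divisible. But this is the direct sum of the stalks of $\sF$ at the
finitely many geometric points of $\Lambda\cap S$. The variety of pairs
$(x,\Lambda)$ with $x\in\Lambda\cap S$ is a Grassmann bundle over $S$, and it
maps onto the Grassmannian. So the points which lie on a general $\Lambda$ fill
a dense open subset of $S$. By Lemma \ref{IC}, $\sF$ is $\mu$-divisible.
\end{proof}

We reduce to one equation by the Cayley trick. Put
$E=L_1\oplus\ldots\oplus L_r$, and let $\rho:P=\P(E)\to Y$ be the projective
bundle with $\rho_*\sO_P(1)=E$. It has dimension $n=N+r-1$. A nonzero section
$f=(f_1,\ldots,f_r)$ of $E$ defines a divisor $D\in|\sO_P(1)|$, and
$P\setminus D$ is an $\A^{r-1}$-bundle over $U$. Thus
\begin{gather}\label{2.6}
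H^{i+2r-2}_c(P\setminus D)=H^i_c(U)(1-r).
\end{gather}
By the Jacobian criterion, $D$ is smooth if and only if $X$ is a smooth
complete intersection. We embed $P$ by $V_1\oplus\ldots\oplus V_r$. Here
$V_i=H^0(Y,L_i)$ if no lifting is used, and otherwise $V_i$ is the space of
those sections which lift. This is an embedding because each $V_i$ embeds $Y$.
In the second case the embedding lifts. Then every transversal linear section
of $P$ over a finite extension of $k$ lifts to a smooth one over an unramified
extension of $\fo$.

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume $f\ne 0$. Put $\mu=\kappa+r-1$. By \eqref{2.6}, it suffices to
verify (i) in Proposition \ref{radon}. Let $D'$ be a general hyperplane section
of $P$ and $X'\subset Y$ the corresponding smooth complete intersection.

If $Y_0=Y_{\bar k}$, then $HT(Y,X')\ge\kappa$ by semicontinuity, applied to the
kernels of $\Omega^s_Y\to\Omega^s_{X'}$. If $Y_0=Y_\C$, we lift $X'$. Then
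$HT(Y_\C,X'_\C)=\kappa$, since the kernels and cokernels of the restriction
maps form variations of Hodge structure on the connected space of smooth
complete intersections. In both cases Lemma \ref{smooth} and \eqref{2.6} give
$(C_0)$.

The fibres of $D'\to Y$ are $\P^{r-1}$ over $X'$ and $\P^{r-2}$ elsewhere. The
Leray spectral sequences of $D'\to Y$ and of $P\to Y$ degenerate for reasons of
weight. They give
$$b_{n-1}(D')-b_{n-1}(P)=b_{N-r}(X')-b_{N-r}(Y).$$
By smooth and proper base change, this equals $b_{N-r}(X_0)-b_{N-r}(Y_0)>0$.
\end{proof}

\section{The proof of Theorem \ref{thmB}}

In the next two propositions, $Y\subset\P^M$ is a smooth connected complex
projective variety of dimension $N$, and $\delta$ is as in \eqref{1.5}. A sheaf
is called acyclic if all its cohomology groups vanish, including $H^0$.

\begin{prop}\label{van}
Let $A$ be an ample line bundle and $s\ge 0$. If
$H^0(Y,\omega\otimes A(s\delta))=0$, then $\Omega^s\otimes A^{-1}$ is acyclic.
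\end{prop}

\begin{proof}
By Kodaira vanishing and Serre duality,
\begin{gather}\label{3.1}
H^i(Y,A^{-1}(-m))=0\quad\text{for } i<N,\ m\ge 0,\\
H^N(Y,A^{-1}(-m))=0\quad\text{for } m\le s\delta.\label{3.2}
\end{gather}
This settles the case $s=0$. Let $s\ge 1$, and let $\sE$ be the vector bundle
associated with the graded module $\Omega^1_{R/\C}$. The Euler sequence
$0\to\Omega^1\to\sE\to\sO\to 0$ gives
\begin{gather}\label{3.3}
0\to\Omega^s\to\wedge^s\sE\to\Omega^{s-1}\to 0.
\end{gather}
By induction $\Omega^{s-1}\otimes A^{-1}$ is acyclic. So
$\Omega^s\otimes A^{-1}$ has the same cohomology as
$\wedge^s\sE\otimes A^{-1}$, which is a direct summand of
$\sE^{\otimes s}\otimes A^{-1}$. By the Akizuki-Nakano theorem,
$H^i(Y,\Omega^s\otimes A^{-1})=0$ for $i<N-s$. It remains to show
\begin{gather}\label{3.4}
H^{N-j}(Y,\sE^{\otimes s}\otimes A^{-1})=0\quad\text{for } 0\le j\le s.
\end{gather}

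Represent the cotangent complex $\mathbb L_{R/\C}$ by a minimal complex
$F_\bullet$ of finitely generated graded free $R$-modules. The transitivity
triangle for $\C\to R\to\C$ gives
$$F_i\otimes_R\C=H_i(\mathbb L_{R/\C}\otimes^L_R\C)=H_{i+1}(\mathbb L_{\C/R}).$$
In characteristic $0$, the algebra ${\rm Tor}^R(\C,\C)$ is the free graded
commutative algebra on $H_*(\mathbb L_{\C/R})$ (\cite{Q}, \S 7). So by
\eqref{1.5}, the generators of $F_i$ have degrees between $0$ and
$1+i(\delta-1)$. Since ${\rm Spec}\,R$ is smooth away from the vertex, the
complex of sheaves associated with $F_\bullet$ is a left resolution of $\sE$.
Its $s$-th tensor power $G_\bullet$ is a left resolution of $\sE^{\otimes s}$,
and
\begin{gather}\label{3.5}
G_j\ \text{ is a sum of sheaves }\sO(-m),\quad 0\le m\le s+j(\delta-1).
\end{gather}
By \eqref{3.1}, each $G_j\otimes A^{-1}$ has cohomology in degree $N$ only.
Hence the group in \eqref{3.4} is a subquotient of
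$H^N(Y,G_j\otimes A^{-1})$. For $j\le s$ one has $m\le s\delta$ in \eqref{3.5},
and this group vanishes by \eqref{3.2}.
\end{proof}

For a vector bundle $E$ of rank $r$ on $Y$, we say that $(Y,E)$ satisfies
$V(\kappa)$ if
\begin{gather}\label{3.6}
\Omega^s\otimes(\wedge^aE\otimes S^jE)^\vee\ \text{ is acyclic for }
a\ge 1,\ s+j<\kappa.
\end{gather}

\begin{prop}\label{hodge}
Assume that $(Y,E)$ satisfies $V(\kappa)$. Put $P=\P(E)$ and $\mu=\kappa+r-1$.
\begin{itemize}
\item[(i)] For all $e\ge 0$, the pair $(P,\sO_P(1)^{\oplus(e+1)})$ satisfies
$V(\mu-e)$.
\item[(ii)] If $U$ is the complement of the zero set of any section of $E$,
then $HT(H^*_c(U))\ge\kappa$.
\end{itemize}
\end{prop}

\begin{proof}
We claim that
\begin{gather}\label{3.7}
\Omega^s_P(-t)\ \text{ is acyclic for } t\ge 1,\ s+t\le\mu.
\end{gather}
The sheaf $\Omega^s_P$ has a filtration with quotients
$\rho^*\Omega_Y^{s-b}\otimes\Omega^b_{P/Y}$, $0\le b\le r-1$. Put $a=r-b\ge 1$.
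By Bott's formula and relative duality,
$$R\rho_*\Omega^b_{P/Y}(-t)=\big(\rho_*\Omega^{a-1}_{P/Y}(t)\big)^\vee[1-r].$$
The bundle $\rho_*\Omega^{a-1}_{P/Y}(t)$ is the image of
$\wedge^aE\otimes S^{t-a}E$ under the Koszul differential. It is $0$ if $t<a$,
and in characteristic $0$ it is a direct summand of
$\wedge^aE\otimes S^{t-a}E$. As $(s-b)+(t-a)=s+t-r<\kappa$, the claim follows
from \eqref{3.6}.

For (i), note that $1\le a\le e+1$ and $s+j<\mu-e$ imply $s+(a+j)\le\mu$, so
that \eqref{3.7} applies.

For (ii) we may assume that the section is not zero. Let $D\subset P$ be the
corresponding divisor and $\sI=\sO_P(-D)$. By \eqref{3.7}, all the terms of the
complex
\begin{gather}\label{3.8}
\sI^\mu\to\sI^{\mu-1}\otimes\Omega^1_P\to\ldots\to\sI\otimes\Omega_P^{\mu-1}
\end{gather}
are acyclic. We recall the argument of \cite{E}, Proposition 1.2. Let
$P'\to P$ be a log resolution of $D$ which is an isomorphism over
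$P\setminus D$, and let $D'$ be the reduced preimage of $D$. In the analytic
topology, the extension by zero of $\C_{P\setminus D}$ maps to \eqref{3.8}, and
\eqref{3.8} pulls back into $\Omega_{P'}^{<\mu}(\log D')(-D')$. So the
surjection
$$H^i_c(P\setminus D,\C)\to H^i_c(P\setminus D,\C)/F^\mu
={\mathbb H}^i\big(P',\Omega_{P'}^{<\mu}(\log D')(-D')\big)$$
factors through the hypercohomology of \eqref{3.8}, which is $0$. Thus
$HT(H^*_c(P\setminus D))\ge\mu$. We conclude by \eqref{2.6}, which over $\C$ is
an isomorphism of mixed Hodge structures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $a\ge 1$ and $s+j<\kappa$. The bundle $\wedge^aE\otimes S^jE$ on $Y_\C$ is
a direct sum of ample line bundles $A$. Since the $L_i$ have nonzero sections,
each $A(s\delta)$ is a subsheaf of
$\det E\otimes S^{j+s}(E\oplus\sO(\delta))$. By the definition of $\kappa$, one
has $H^0(Y_\C,\omega\otimes A(s\delta))=0$. Proposition \ref{van} now shows
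that
\begin{gather}\label{3.9}
(Y_\C,E)\ \text{ satisfies } V(\kappa).
\end{gather}

Embed $P=\P(E)$ as in Section 2, and put $\mu=\kappa+r-1$. For a general
$\Lambda$ of dimension $e$, Bertini's theorem says that $Z_\Lambda$ is a
transversal intersection of $e+1$ hyperplane sections, possibly empty. We lift
it. By Proposition \ref{hodge} (i), we may apply Proposition \ref{hodge} (ii)
to the pair $(P_\C,\sO(1)^{\oplus(e+1)})$. This gives
$HT(P_\C,Z_{\Lambda,\C})\ge\mu-e$. So $(C_e)$ holds for all $e$ by Lemma
\ref{smooth}. The theorem follows from Proposition \ref{radon} (ii) and
\eqref{2.6}.
\end{proof}

\begin{rmk}\label{ex}
A smooth conic $X_0\subset\P^2_\C$ has $HT(\P^2,X_0)=2$ and
$b_1(X_0)=b_1(\P^2)$. If $X$ is a pair of distinct rational lines, then
$|U(k)|=q^2-q$. So Theorem \ref{thmA} is false without the condition on the
Betti numbers. Next, let $Y$ be a smooth quadric of dimension $2m+1\ge 3$, so
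that $\iota=2m+1$ and $\delta=2$. If $X$ is a split smooth hyperplane section,
then $|U(k)|=q^{2m+1}-q^m$. The exponent $m$ is the one given by \eqref{1.7},
while the denominator $d_1=1$ would give $2m$.
\end{rmk}

The following proposition shows that \eqref{1.7} is optimal for $d_1\ge\delta$
in a large class of cases. It applies for example to Grassmannians, for which
$\delta=2$ (\cite{BK}, Chapters 2 and 3).

\begin{prop}\label{sharp}
Let $Y\subset\P^M_k$ be smooth, geometrically connected, projectively normal
and Frobenius split, with $\omega_Y=\sO(-\iota)$, $\iota\ge 1$. Let
$d_1\ge\ldots\ge d_r\ge 1$, and let $\kappa\ge 0$ be the least integer with
$d_1+\ldots+d_r+\kappa d_1\ge\iota$. Then there are forms $f_i$ of degree $d_i$
over $k$ such that $pq^\kappa$ does not divide $|U(k)|$.
\end{prop}

\begin{proof}
Since $Y$ is Frobenius split, $H^i(Y,\sO(-\iota))=0$ for $i<N$, and the
$p$-th power map $\phi$ from the line $H^N(Y,\sO(-\iota))$ to
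$H^N(Y,\sO(-p\iota))$ is injective. By Serre duality, $\tau\phi\ne 0$ for some
form $\tau$ of degree $(p-1)\iota$. The $(p-1)$-th powers of linear forms span
the forms of degree $p-1$. So we may take $\tau=g^{p-1}$, where
$g=l_1\cdots l_\iota$ is a product of linear forms over $k$. This means that
Frobenius is bijective on the line $H^N(Y,\sO(-{\rm div}\,g))$. By the trace
formula modulo $p$ (\cite{Fu}), applied to $Y$ and to ${\rm div}\,g$, the
number of rational points with $g\ne 0$ is prime to $p$. By inclusion and
exclusion, some subset of the $l_u$ is a system of equations with $|U(k)|$
prime to $p$.

The norm form of $\F_{q^d}/\F_q$ turns $d$ linear equations, or fewer, into one
equation of degree $d$ with the same rational zeros. So $|U(k)|$ is prime to
$p$ for some system with $\kappa+1$ equations of degree $d_1$ and further
equations of degrees $d_2,\ldots,d_r$.

We remove the extra equations by averaging, as in \cite{Ho}. Take a system with
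equations $g_0,\ldots,g_m$ of degree $d_1$, $m\ge 1$, and further equations of
degrees $d_2,\ldots,d_r$. For a hyperplane $W\subset k^{m+1}$, define $U_W$ by
replacing the $g_u$ by the $m$ linear combinations given by a basis of $W$.
Define $U'$ by replacing them by $m$ zero forms. A rational point of
$U\setminus U'$ lies in all the $U_W$ but one. Hence
$$\sum_W|U_W(k)|-|U'(k)|=(q+\ldots+q^m)\,|U(k)|.$$
So if $pq^c$ does not divide $|U(k)|$, then $pq^{c+1}$ fails to divide one of
the terms on the left. Applying this $\kappa$ times proves the proposition.
\end{proof}

We end with the bound which is independent of the number of equations. The
{\it level} of a mixed Hodge structure is the maximum of $|a-b|$ over its
nonzero Hodge numbers $h^{a,b}$. Over $k$, an eigenvalue of Frobenius of weight
$w$ has level $w-2c$, where $q^c$ is the largest power of $q$ dividing it. The
level of a cohomology group is then the maximum over its eigenvalues. In both
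cases the level is unchanged by Tate twists, and an upper bound for it passes
to subquotients and to extensions.

\begin{thm}\label{level}
Let $Y\subset\P^M$ be smooth, projective and geometrically connected of
dimension $N\ge 1$. Assume that $Y$ is defined over $\C$, or is the special
fibre of a smooth closed subscheme of $\P^M_\fo$. Let $\iota$ and $\delta$ be
as in \eqref{1.7}, and let $d\ge\delta/2$. If $X\subset Y$ is defined by any
number of forms of degree $\le d$, then
\begin{gather}\label{3.10}
{\rm level}\,H^*(X)\le\max\Big\{{\rm level}\,H^*(Y),\ N-\frac{\iota}{d}\Big\}.
\end{gather}
\end{thm}

\begin{proof}
Let $\lambda$ be the right hand side. We first show that
\begin{gather}\label{3.11}
{\rm level}\,H^{N-r}(T)\le\lambda
\end{gather}
whenever $T\subset Y$ is defined by $r$ forms of degree $\le d$. This is clear
for $r=0$. For $r\ge 1$, the exponent \eqref{1.7} satisfies
$rd+2d\kappa\ge\iota$. The image of $H^{N-r}(T)$ in $H_c^{N-r+1}(Y\setminus T)$
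has weights $\le N-r$, as $T$ is proper. Over $k$ it is $\kappa$-divisible by
Theorem \ref{thmB}. Over $\C$ it has Hodge type $\ge\kappa$ by \eqref{3.9} and
Proposition \ref{hodge}. So its level is at most $N-r-2\kappa\le N-\iota/d$.
The kernel comes from $H^{N-r}(Y)$. This proves \eqref{3.11}.

We may assume that $X$ is defined by a vector space of forms of degree $d$. Let
$f_1,\ldots,f_{N+1}$ be general elements of it, and let $X_e\subset Y$ be
defined by $f_1,\ldots,f_e$. Then $\dim(X_e\setminus X)\le N-e$. In particular
$X_{N+1}=X$ as a set, and $Y\setminus X$ is stratified by the affine varieties
$$A_e=X_e\setminus X_{e+1},\quad 0\le e\le N.$$
It suffices to bound the level of $H^*_c(A_e)$. Since $A_e$ is defined by $e$
equations in the smooth affine variety $\{f_{e+1}\ne 0\}\subset Y$, formula
\eqref{2.3} gives $H^i_c(A_e)=0$ for $i<N-e$.

For the other degrees we use the Gysin form of the weak Lefschetz theorem
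(\cite{WZ}, Lemma 3.9). If $A\subset\P^M$ is locally closed and $H$ is a
general hyperplane, it gives a surjection
$H^{i-2}_c(A\cap H)(-1)\to H^i_c(A)$ for $i>\dim A$, compatible with Frobenius,
resp.\ with the mixed Hodge structures. Let $j\ge 0$ and $r=e+j$. Let $T$ and
$T'$ be the intersections of $X_e$ and $X_{e+1}$ with $j$ general hyperplanes.
Then $H_c^{N-e+j}(A_e)$ is a quotient of $H_c^{N-r}(T\setminus T')(-j)$. In the
exact sequence
$$H^{N-r-1}(T')\to H^{N-r}_c(T\setminus T')\to H^{N-r}(T),$$
the variety $T'$ is defined by $r+1$ forms, and $T$ by $r$ forms. So
\eqref{3.11} applies to both ends.
\end{proof}

\begin{rmk}
If $r=\lceil\iota/d\rceil$ satisfies $1\le r\le N$, a general complete
intersection of $r$ forms of degree $d$ in $Y_\C$ has a nonzero canonical form,
so its middle cohomology has level $N-r$. Thus the term $N-\iota/d$ in
\eqref{3.10} is optimal. For $Y=\P^N$ and $d\ge 2$, the bound is $N-(N+1)/d$.
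For instance, every variety defined by quadrics in $\P^N$ has level at most
$(N-1)/2$.
\end{rmk}

\end{document}
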